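\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\Tr}{Tr}
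\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Prob}{Prob}

\title{Classifying existentially closed II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the separable existentially closed II$_1$ factors. The complete invariant is a measure class on the circle, read off from the representations in the factor of one explicit property (T) group, and we determine which measure classes occur. We also show that every locally universal factor contains every computable tracial von Neumann algebra, with no need to pass to an ultrapower.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, tracial von Neumann algebras other than ultrapowers are separable, and embeddings are unital and trace preserving. We write $\R$ for the hyperfinite II$_1$ factor and fix a free ultrafilter $\U$ on $\N$. A II$_1$ factor $M$ is \textbf{locally universal} if every tracial von Neumann algebra embeds in $M^\U$. It is \textbf{existentially closed (e.c.)} if every extension of $M$ embeds in $M^\U$ over $M$.

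Goldbring \cite{Go} used e.c.\ factors to obtain a version of Popa's factorial commutant embedding property: every property (T) factor embeds with factorial commutant in the ultrapower of an infinitely generic factor. The factors in his argument come from abstract chain constructions, which leads to the following.

\begin{question}
What are the e.c.\ factors, and which algebras do they contain?
\end{question}

To state the answer, let $G$ be the group of integer $5\times5$ matrices
$$\begin{pmatrix}1&*&*\\0&A&*\\0&0&1\end{pmatrix},\qquad A\in\SL_3(\Z).$$
Its center is generated by the elementary matrix $\zeta=e_{15}(1)$. For a homomorphism $\pi:G\to U(M)$, let $\nu_\pi\in\Prob(\T)$ be the spectral measure of $\pi(\zeta)$.

\begin{theoremA}
For each e.c.\ factor $M$ there is $\mu_M\in\Prob(\T)$ such that the measures $\nu_\pi$, for $\pi:G\to U(M)$, are exactly the probability measures $\nu\ll\mu_M$. For e.c.\ factors $M$ and $N$:
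\begin{enumerate}
\item $M$ embeds in $N$ if and only if $\mu_M\ll\mu_N$;
\item $M\cong N$ if and only if $\mu_M$ and $\mu_N$ are equivalent.
\end{enumerate}
The measures that occur are exactly the Scott measures.
\end{theoremA}

Being a Scott measure (Definition \ref{scottdef}) is a recursion-theoretic closure property that makes no reference to operator algebras. Every countable Scott set, that is, every countable $\omega$-model of weak K\"onig's lemma, provides one. In Section 7 we use this to describe an extensive family of infinitely generic factors. Theorem A also implies that every e.c.\ factor is isomorphic to its opposite.

Call a tracial von Neumann algebra \textbf{computable} if it is generated by a sequence of unitaries whose $*$-moments are uniformly computable. An example is $L(\Gamma)$ for any group $\Gamma$ with solvable word problem.

\begin{theoremB}
Every locally universal II$_1$ factor contains every computable tracial von Neumann algebra. If $\Gamma$ is a countable property (T) group, then $L(\Gamma)$ embeds in every e.c.\ factor if and only if $\Gamma$ has solvable word problem.
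\end{theoremB}

By Ozawa \cite{Oz}, no separable factor contains all separable factors. Theorem B says that local universality already forces universality for the computable ones.

Structural properties of e.c.\ factors were obtained in \cite{GHS,FGHS,Go,CDI,CDI2,IT}, and Arulseelan and Manzoor \cite{AM} deduced from Lin's theorem $\mathrm{MIP}^{\mathrm{co}}=\mathrm{coRE}$ \cite{Lin} that no locally universal factor is itself computable. Our results are modeled on the theory of e.c.\ groups. Theorem B corresponds to the theorem of Neumann and Macintyre \cite{Neu,Mac}, and Theorem A to Ziegler's classification \cite{Zie}. That theory rests on Higman's embedding theorem \cite{Hig}, and the lack of such tools for factors is noted in \cite{Go2}.

Most of this paper is devoted to a substitute for Higman's theorem that tolerates errors in $2$-norm (Theorems \ref{convex} and \ref{realize}). Its proof follows the plan of alternating compression and gap amplification from \cite{MIP,Lin}. The additional requirement here is that the process must converge near the tuple with which it starts. We do not use the main theorems of \cite{MIP,Lin}. The two substantial results that we import are the soundness of the tensor code test \cite{tensor} and the quantitative Higman theorem of \cite{BORS}.

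\section{Laws and tests}

A \textbf{tuple} is a finite tuple of unitaries in a tracial von Neumann algebra, and $\|x-y\|_2=\max_i\|x_i-y_i\|_2$. The \textbf{law} of a $k$-tuple $x$ is the trace $w\mapsto\tau(w(x))$ on the free group $F_k$. Laws form a compact convex set $\cL_k$. Unless a Hilbert space is named, representations take values in tracial von Neumann algebras. We identify a representation of a finitely generated group $\Gamma$ with the images of the generators, and write $\cL(\Gamma)$ for the set of their laws.

The \textbf{defect} of $x$ for a finite set of words $R$ is $\max_{w\in R}\|w(x)-1\|_2$. A word $w$ has \textbf{area} at most $A$ over $R$ if it is a product of at most $A$ conjugates of elements of $R^{\pm1}$. In that case $\|w(x)-1\|_2$ is at most $A$ times the defect.

\begin{fact}\label{ext}\
\begin{enumerate}
\item Countably many extensions of $M$ embed over $M$ in a common extension.
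\item Two families of unitaries in $M$ with the same law are unitarily conjugate in an extension.
\item If $\pi$ is a representation of $\Gamma$ and $\lambda$ is the regular one, then $\pi\otimes\lambda$ and $\lambda$ have the same law.
\end{enumerate}
\end{fact}

The first two items come from amalgamated free products and HNN extensions. We use the first without comment.

\begin{lemma}\label{words}\
\begin{enumerate}
\item Every unitary is a product of four symmetries in an extension.
\item There are words $z_\nu\in F_4$ of length $O(|\nu|+1)$, for $\nu\in\{0,1\}^*$, such that every family of unitaries indexed by $\{0,1\}^*$ has the form $(z_\nu(v))_\nu$ for a $4$-tuple $v$ in an extension.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $g=(g\otimes h)(1\otimes h^*)$ with $h$ a Haar unitary. Both factors are Haar, so each is a product of two symmetries after amalgamating with the algebra of the infinite dihedral group.

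(2) Let $F_4=\langle a,b,c,t\rangle$. Let $a_\nu$ be the conjugate of $a$ by the positive word in $b,c$ that spells $\nu$, and put $z_\nu=ta_\nu t^{-1}a_\nu^{-1}$. The $a_\nu$ are free. Given unitaries $x_\nu$, Fact \ref{ext} provides $t$ conjugating each $1\otimes a_\nu$ to $x_\nu\otimes a_\nu$.
\end{proof}

Following \cite{BV}, let $W(\lambda,\lambda')$ be the minimum of $\|x-y\|_2$ over tuples with laws $\lambda,\lambda'$ in a common algebra. This is a complete metric on $\cL_k$. It is lower semicontinuous for the compact topology, and its own topology is finer. Moreover, $W^2$ is convex and $W(\lambda,(1-s)\lambda+s\lambda')\le2\sqrt s$. Distances between laws always refer to $W$, whereas ``open'' refers to the compact topology.

A subset of the Hilbert cube is \textbf{effectively closed} if its complement is the union of a computably enumerable (c.e.) family of rational open boxes. By compactness, such sets are preserved by computable images as well as by computable preimages and intersections. Examples are $\cL_k$, the set $\cL(\Gamma)$ for finitely presented $\Gamma$, and $\{(\lambda,\lambda'):W(\lambda,\lambda')\le\e\}$ for rational $\e$. We identify $\Prob(\T)$ with $\cL_1$.

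\begin{defn}
Let $\cC_0\subseteq\cC\subseteq\cL_k$. An \textbf{$\e$-test} for $(\cC_0,\cC)$ is an open subset of some $\cL_{k+l}$ whose projection to $\cL_k$ contains $\cC_0$ (\textbf{completeness}) and consists of laws within $\e$ of $\cC$ (\textbf{soundness}). We call $\cC$ \textbf{testable} if $(\cC,\cC)$ has an $\e$-test for every $\e>0$.
\end{defn}

The image of a testable set under a tuple of words is testable. We end this section with three perturbation results. In the first two, $(\cN,\Tr)$ is semifinite.

\begin{lemma}[Connes' trick \cite{Co}]\label{cut}
Let $h=h^*\in\cN$, let $x\in\cN\cap L^2(\cN)$, and put $q_\theta=1_{(\theta,\infty)}(h)$. Then
$$\int\|q_\theta x-xq_\theta\|_2^2\,d\theta\le\|x\|_2\,\|hx-xh\|_2,$$
and $\|f(h)x-xf(h)\|_2\le\operatorname{Lip}(f)\|hx-xh\|_2$ for Lipschitz $f$.
\end{lemma}

\begin{proof}
Let $m$ be the joint spectral measure at $x$ of left and right multiplication by $h$. The integral equals $\int|s-t|\,dm(s,t)$, so Cauchy--Schwarz applies. Also $\|f(h)x-xf(h)\|_2^2=\int|f(s)-f(t)|^2dm(s,t)$.
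\end{proof}

\begin{lemma}\label{corner}
Let $e,q\in\cN$ be projections with $\Tr(e)=1$ and $\|e-q\|_2\le\e\le1/4$. There are embeddings $\alpha,\beta$ of $e\cN e$ and $q\cN q$, with normalized traces, in a common tracial algebra such that $\|\alpha(x)-\beta(y)\|_2=O(\|x-y\|_2+\e)$ for all contractions $x,y$.
\end{lemma}

\begin{proof}
By the structure of pairs of projections, after conjugating $q$ by a unitary $u$ with $\|u-1\|_2=O(\e)$ we may assume that $q$ commutes with $e$. Then $f=e\vee q$ has trace $1+O(\e^2)$. Identify the subalgebra $e\cN e\oplus\mathbb C(f-e)$ of $f\cN f$ with a subalgebra of a suitably weighted $e\cN e\oplus e\cN e$, amalgamate over it, and put $\alpha(x)=x\oplus x$. This is within $O(\e)$ of $x\in f\cN f$. Do the same for $q$.
\end{proof}

With Lemma \ref{corner}, the Gowers--Hatami theorem \cite{GH,DOT} reads as follows.

\begin{fact}\label{gh}
Let $y$ be a unitary-valued map on a finite group with $\|y_gy_h-y_{gh}\|_2\le\delta$ for all $g,h$. Then there is a representation $\rho$ in an extension with $\sup_g\|\rho(g)-y_g\|_2=O(\delta)$, the constant being absolute.
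\end{fact}

\section{Commuting copies}

If $u$ satisfies some group relations, then so do its tensor powers. Conversely, we now show that a tuple whose ``tensor powers'' nearly satisfy the relations is close to a much better solution. This plays the role of parallel repetition \cite{BVY}. The use of commuting copies was also suggested by \cite{Mon}.

\begin{prop}\label{amp}
Let $R$ be a set of $N$ words of length at most $\ell$ in $r$ letters. Let $u(S)$, for $S\subseteq[m]$, be $r$-tuples in $M$ of defect at most $\e$. Suppose that for all $s,s'$ and all disjoint $S,S'$,
\begin{align*}
\|u_s(S\cup S')-u_s(S)u_s(S')\|_2&\le\e,\\
\|u_s(S)u_{s'}(S')-u_{s'}(S')u_s(S)\|_2&\le\e.
\end{align*}
Then there is a tuple $u'$ of defect $O(\ell^2m^{-1/40})$ such that
$$W\Big(\law u',\ \frac1m\sum_{i=1}^m\law u(\{i\})\Big)=O\big(\ell^2(\e+m^{-1/40})\big).$$
The constants depend only on $r$ and $N$.
\end{prop}

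\begin{proof}
We may assume that $m$ is large and $\e$ is small. Write $x\approx_\gamma y$ for $\|x-y\|_2=O(\gamma)$. Let $A=\{0,1\}^r$. An element $a\in A^m$ is a list of sets $S_1,\dots,S_r$, and we put $U(a)=u_1(S_1)\cdots u_r(S_r)$. Then
\begin{equation}\label{add}
U(a+b)\approx_\e U(a)U(b)\quad\text{whenever $a,b$ have disjoint supports in $[m]$.}
\end{equation}
Set $k=\lfloor m^{1/20}\rfloor$, $f=\lfloor(m-k)/2\rfloor$ and $\eta=m^{-9/40}$. Inject $k+2f$ places into $[m]$ uniformly at random, and fill any remaining coordinate with $0$. Including this randomness in the algebra, we obtain unitaries $U(p,z,b)$ in an extension $M_1$, for $p\in A^k$ and $z,b\in A^f$.

\emph{Step 1: changing one letter.} In $\cN=B(\ell^2(A^f))\otimes M_1$, with the trace $\Tr\otimes\tau$, let $X_p$ be the matrix with $(z,b)$ entry $|A|^{-f}U(p,z,b)$. Thus $\|X_p\|\le1=\|X_p\|_2$. Suppose that $p_j=p'_j$. We claim that replacing this common letter by another changes $X_pX_{p'}^*$ by at most $2\sqrt{|A|/f}$ in $2$-norm.

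The $(z,z')$ entry of this matrix is $|A|^{-f}\E_b\,U(p,z,b)U(p',z',b)^*$. Fix $z,z'$. Condition on the set $J$ of images of the place $j$ and the $b$-places, and on the images of all the other places. The product of the two unitaries is then a function $h$ of their common letters $c\in A^J$. The expectation above is $\E[h\mid c_i=p_j]$, where the image $i$ of $j$ is uniform in $J$. The functions $\E[h\mid c_i]-\E h$, for $i\in J$, are orthogonal. Hence, for each letter $\sigma$,
$$\sum_{i\in J}\big\|\E[h\mid c_i=\sigma]-\E h\big\|_2^2\le|A|.$$
Averaging proves the claim. It also holds for $X_p^*X_{p'}$, with $z$ in the role of $b$.

Put $T_p=X_pX_0^*$ and $T=T_0$. Since $k/\sqrt f=O(\eta^2)$, at most $k$ changes of letters give
$$X_p^*X_p\approx_{\eta^2}X_0^*X_0,\qquad X_pX_p^*\approx_{\eta^2}T,\qquad X_{p+p'}X_{p'}^*\approx_{\eta^2}T_p,$$
where, here and below, $p$ and $p'$ have disjoint supports. Consequently
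\begin{equation}\label{gram}
T_pT_p^*\approx_{\eta^2}T^2,\qquad T_pT_{p'}\approx_{\eta^2}X_{p+p'}X_{p'}^*X_{p'}X_0^*\approx_{\eta^2}TT_{p+p'}.
\end{equation}
In particular $T_pT\approx_{\eta^2}TT_p$.

\emph{Step 2: nearly commuting copies.} Adjoin to the center of $\cN$ a uniform random variable $\theta\in[1/3,2/3]$, and let $q=1_{(\theta,1]}(T)$. By Lemma \ref{cut}, each $T_p$ commutes with $q$ and with $T^{-1}q$ up to $O(\eta)$. By \eqref{gram}, the elements $Y_p=T^{-1}qT_pq$, which have norm at most $3$, satisfy $Y_pY_p^*\approx_\eta q$ and $Y_pY_{p'}\approx_\eta Y_{p+p'}$. Polar decomposition gives unitaries $\widetilde U(p)\approx_\eta Y_p$ of $q\cN q$.

Let $v$ be the column with entries $|A|^{-f/2}U(0,z,0)$. Then $e=vv^*$ is a projection of trace $1$, and \eqref{add} gives $T_p\approx_\e vU(p,0,0)v^*$. Hence $T\approx_\e e$ and $T\approx_\e T^2$, so that $q\approx_\e T^{-1}q\approx_\e e$. It follows that $Y_p\approx_\e vU(p,0,0)v^*$. By Lemma \ref{corner}, we may work in a single tracial algebra in which
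\begin{equation}\label{decoded}
\widetilde U(p+p')\approx_\eta\widetilde U(p)\widetilde U(p'),\qquad\widetilde U(p)\approx_{\e+\eta}U(p,0,0).
\end{equation}
Let $u^j_s=\widetilde U(p)$, where $p$ has the $s$th basis vector of $A$ in place $j$ and is $0$ elsewhere. The tuples $u^1,\dots,u^k$ commute with one another up to $O(\eta)$. The law of each is within $O(\e+\eta)$ of $\frac1m\sum_i\law u(\{i\})$.

\emph{Step 3: finding a good copy.} For $w\in R$ put $B_j^w=\prod_{i<j}\frac12(1+w(u^i))$. For every $I\subseteq[k]$, rearranging factors and using \eqref{decoded} shows that $\prod_{i\in I}w(u^i)$ is within $O(\ell\e+k^2\ell^2\eta)$ of $w(u(S))$, where $S$ is the random image of $I$. Since $B_j^w$ is an average of such products,
$$\|B_j^w-1\|_2=O(\ell\e+\ell^2m^{-1/8}).$$
By the parallelogram law, $\|B_j^w(1-w(u^j))\|_2^2=4\|B_j^w\|_2^2-4\|B_{j+1}^w\|_2^2$. We may therefore fix $j$ with $\|B_j^w(1-w(u^j))\|_2^2\le4N/k$ for all $w\in R$.

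The operator $h=\sum_w|1-B_j^w|^2$ commutes with $u^j$ up to $O(k\ell\eta)$. By Lemma \ref{cut}, for some $\theta'\in[1/8,1/4]$ the projection $e'=1_{[0,\theta']}(h)$ commutes with $u^j$ up to $O(\kappa)$, where $\kappa=(k\ell\eta)^{1/2}\le\ell^{1/2}m^{-7/80}$. We have $\tau(1-e')\le8\tau(h)$ and $\|(1-B_j^w)e'\|\le1/2$. Thus
$$\|e'(1-w(u^j))\|_2\le2\|B_j^we'(1-w(u^j))\|_2=O(k^{-1/2}+\ell\kappa).$$
Let $u'_s$ be the sum of $1-e'$ and a unitary of the corner at $e'$ that is within $O(\kappa)$ of $e'u_s^je'$. This tuple is as required.
\end{proof}

\section{Testing the regular trace}

The hypothesis of Proposition \ref{amp} involves $2^m$ tuples. In this section we derive it from a bounded number of relations, losing only a power of $\log m$, and then iterate.

\begin{fact}[\cite{BORS}]\label{bors}
A finitely generated group with word problem in NP embeds in a finitely presented group with polynomial Dehn function.
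\end{fact}

For $n=\langle e,j\rangle$ (the Cantor pairing), let $\Sigma_n$ be the set of group words in symbols $Z_\nu$, $\nu\in\{0,1\}^*$, that the $e$th Turing machine outputs on the inputs $(n,y)$, $y\in\{0,1\}^*$. The next proof is a version of Higman's rope trick.

\begin{prop}\label{succinct}
There are constants $r,N$, words $z_\nu(u)$ in $u_1,\dots,u_r$, and sets $R_n$ of at most $N$ words, computable in time polynomial in $n$, with the following properties.
\begin{enumerate}
\item $R_n$ consists of the squares $u_s^2$ and of commutators $[g,u_s]$, where $g$ is a word.
\item Every unitary solution of $\Sigma_n$ has the form $Z_\nu=z_\nu(u)$ for a solution $u$ of $R_n$ in an extension.
\item A word output on $(n,y)$ within $T$ steps has, after this substitution, area over $R_n$ polynomial in $n+|y|+T$.
\end{enumerate}
\end{prop}

\begin{proof}
Regard outputs as elements of $F_4$ by Lemma \ref{words}(2). Let $F'=F_4*\langle c_0,c_1\rangle$ and $F''=F'*\langle d\rangle$ be free. Encode pairs $(y,T)$, with $T$ in unary, by positive words $\gamma$ in $c_0,c_1$. Let $w_{n,\gamma}$ be the output on $(n,y)$ if it appears within $T$ steps, and $1$ otherwise. Let $H\le F''$ be generated by the elements $d^n\gamma w_{n,\gamma}\gamma^{-1}d^{-n}$.

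The normal closure of $F_4$ in $F''$ is the free product of the conjugates of $F_4$ by elements of $\langle c_0,c_1,d\rangle$, and $H$ is a free product of cyclic subgroups of distinct factors. So membership in $H$ can be decided syllable by syllable, in polynomial time. By Britton's lemma, $D=\langle F'',\sigma\mid[\sigma,H]=1\rangle$ has word problem in P. Embed $D$ in a group $K$ as in Fact \ref{bors}.

The subgroup $K_n$ generated by $d^nF'd^{-n}$ and its conjugate by $\sigma$ is the double of $F'$ over $\langle\gamma w_{n,\gamma}\gamma^{-1}:\gamma\rangle$. It has twelve natural generators $g$, which are words of length $O(n+1)$ in $K$. Let $\phi(g)$ be the corresponding generator of $F_4$ for the four that come from $F_4$ in the first copy, and let $\phi(g)=1$ for the other eight. Let $Q_n$ be generated by $K$, a new copy of $F_4$ commuting with $K$, and a letter $t'$, subject to
$$t'gt'^{-1}=\phi(g)g,$$
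where $\phi(g)$ is read in the new copy.

A representation of $F_4$ killing $\Sigma_n$, composed with $\phi$, defines a representation of $K_n$. Tensoring with $L(K)$ and using Fact \ref{ext}, we extend the given representation to $Q_n$. Next, let $h$ and $h'$ be $\gamma w_{n,\gamma}\gamma^{-1}$ written in the first six and the last six generators. The relation $h=h'$ has polynomial area in $K$. Conjugating it by $t'$ gives $w_{n,\gamma}h=h'$ at polynomial cost. So (2) and (3) hold for $Q_n$.

To arrange (1), write $Q_n=\langle x_1,\dots,x_k\mid P_n\rangle$. Take $4(k+1)$ involutions as generators. Let $y_1,\dots,y_k,t''$ be their products in groups of four, and put $x_i=t''y_it''^{-1}y_i^{-1}$. Require that every $x_i$ commutes with the involutions making up $y_1,\dots,y_k$, and that every $w(y)$, $w\in P_n$, commutes with those making up $t''$. Then
$$w(x)w(y)=w(x_1y_1,\dots,x_ky_k)=t''w(y)t''^{-1}=w(y),$$
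so $w(x)$ has area $O(|w|^2)$. Conversely, given a representation $x$ of $Q_n$, let $y$ be the regular representation in a second tensor factor, and factor it into symmetries in an extension of that factor. Obtain $t''$ from Fact \ref{ext} and factor it as well.
\end{proof}

Let $\F$ be the field with $2^t$ elements. Two projective measurements $(A_a)$ and $(B_a)$ in a tracial von Neumann algebra \textbf{disagree} with probability $1-\sum_a\tau(A_aB_a)$. The following is \cite[Theorem 4.1]{tensor} for the code of affine functions on $\F$, with the free parameter there set to $24n^2t$.

\begin{fact}\label{code}
There is a constant $C$ with the following property. Suppose we have projective measurements in a tracial von Neumann algebra as follows: $A^\xi$, with outcomes in $\F$, for each $\xi\in\F^n$; one with outcomes in $\F^2$ for each pair of points; and one for each axis-parallel line, whose outcomes are the affine functions on it. Suppose that each pair or line measurement, evaluated at any of its points $\xi$, disagrees with $A^\xi$ with probability at most $\gamma$. Then there is a projective measurement, whose outcomes are the multilinear polynomials on $\F^n$, such that its value at a uniform $\xi$ disagrees with $A^\xi$ with probability at most $C(nt)^C(\gamma+2^{-t})^{1/C}$.
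\end{fact}

The translation of this fact into group stability is due to Chapman, Vidick and Yuen \cite{CVY}. We need the following variant. Let $V_n$ be the additive group of $(\F^2)^{\otimes n}$, and let $\Pi_n$ be its set of pure tensors. A \textbf{short identity} is a relation $y_{p_1}\cdots y_{p_l}=1$ with $p_i\in\Pi_n$, $l\le n+6$ and $\sum p_i=0$.

\begin{lemma}\label{pure}\
\begin{enumerate}
\item If unitaries $(y_p)_{p\in\Pi_n}$ satisfy the short identities up to $\delta$, then there is a representation $\rho$ of $V_n$ in an extension with $\|\rho(p)-y_p\|_2\le C'(nt)^{C'}(\delta+2^{-t})^{1/C'}$ for all $p\in\Pi_n$. Here $C'$ is absolute.
\item Suppose $2n\le2^t$. In a unitary representation of $V_n$ on a Hilbert space, a vector moved at most $\delta$ by each element of $\Pi_n$ is moved at most $4\delta$ by each element of $V_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p_\xi=\bigotimes_i(1,\xi_i)$. By the trace of $\F/\F_2$, the characters of an $\F$-vector space correspond to its $\F$-linear functionals. A functional $\psi$ on $V_n$ corresponds to the multilinear polynomial $\xi\mapsto\psi(p_\xi)$.

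(1) Apply Fact \ref{gh} to $y$ on each group $\F p_\xi$, and to $\alpha p_\xi+\alpha'p_{\xi'}\mapsto y_{\alpha p_\xi}y_{\alpha'p_{\xi'}}$ for $\xi\ne\xi'$. If $\xi,\xi'$ lie on an axis-parallel line, the latter group contains $\F p_{\xi''}$ for every $\xi''$ on that line. The spectral measures of the resulting representations are measurements as in Fact \ref{code}. Two of them, coming from $\rho_1$ and $\rho_2$, disagree at $\xi$ with probability
$$\tfrac12\E_\alpha\|\rho_1(\alpha p_\xi)-\rho_2(\alpha p_\xi)\|_2^2=O(\delta^2).$$
Fact \ref{code} gives $\rho$ satisfying the estimate on average over the tensors $\alpha p_\xi$.

Now let $p=\bigotimes v_i$ be any pure tensor. We may assume $2^t>n+1$, since otherwise the estimate is trivial. Choose $v_i'\in\F^2$ uniformly and independently. Interpolating $\beta\mapsto\bigotimes(v_i+\beta v_i')$ at $n+1$ nonzero points writes $p$ as a sum of $n+1$ pure tensors. The distribution of each is within $O(n2^{-t})$ in total variation of that of $\alpha p_\xi$. One more short identity finishes the proof.

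(2) A nonzero multilinear polynomial vanishes at a uniform point with probability at most $n2^{-t}\le1/2$. So the average of the operators representing the $\alpha p_\xi$ has norm at most $1/2$ on the complement of the invariant vectors.
\end{proof}

The use of a spectral gap, as in (2), to pass from a few commutation relations to all of them is due to de la Salle \cite{dlS}. The device below of a machine that searches for a proof of its own failure appears in \cite{MNY,Lin}.

\begin{thm}\label{regular}
Let $\Gamma$ be a finitely generated group with solvable word problem and regular trace $\lambda_\Gamma$. Then $(\{\lambda_\Gamma\},\cL(\Gamma))$ has an $\e$-test for every $\e>0$.
\end{thm}

\begin{proof}
At level $j\ge1$, take $n=t=j^2$ and $m=t2^n$. A basis of $\F$ over $\F_2$ identifies $V=V_n$ with $\F_2^m$, and hence with the subsets of $[m]$. The singletons and $[m]$ itself are pure tensors. Identify $V_{n+1}$ with $V\oplus V$. Let $c\in V$ act on $V\oplus V$ by exchanging the two copies of each coordinate in $c$.

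If $c$ and $p=(\alpha,\alpha')\otimes a$ are pure, then
$$c\cdot p=p+(1,1)\otimes\big(c\cap(\alpha+\alpha')a\big)$$
is an explicit sum of $t^2+1$ pure tensors. Indeed, every $\F_2$-bilinear map $\F\times\F\to\F$, including bitwise multiplication, is a linear combination of the maps $(x,y)\mapsto x^{2^i}y^{2^{i'}}$ with $0\le i,i'<t$. Applied coordinatewise, these maps preserve pure tensors.

\emph{The machine.} Reserve fixed symbols $Z_\nu$ for the generators $x$ of $\Gamma$, and let $x(u)$ denote the corresponding words from Proposition \ref{succinct}. Use further symbols, with names of length polynomial in $j$, for $u_s(p)$ ($s\le r$, $p\in\Pi_{n+1}$), $\sigma(c)$ ($c\in\Pi_n$) and $\kappa_i$ ($i\le m$).

On input $(\langle e,j\rangle,y)$, our machine first spends $j$ steps on a fixed exhaustive search. It looks for a level $j'$ and a word $w$, nontrivial in $\Gamma$, such that $w(x(u))=1$ in $\langle u\mid R_{\langle e,j'\rangle}\rangle$. It then outputs the relation described by $y$, provided that this relation is either

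\smallskip
\noindent(R0) a relation among the $x$ that holds in $\Gamma$,
\smallskip

\noindent or, if the search has not succeeded, one of the following:
\begin{enumerate}
\item[(R1)] a short identity for one of the families $u_s(\cdot)$ or $\sigma(\cdot)$;
\item[(R2)] $\sigma(c)u_s(p)\sigma(c)^{-1}=\prod_lu_s(p_l)$, where $c\cdot p=\sum_lp_l$ as above;
\item[(R3)] $[u_s(p,0),u_{s'}(0,p')]=1$, for $p,p'\in\Pi_n$;
\item[(R4)] $[g(u([m],0)),u_s(p,0)]=1$, for $[g,u_s]\in R_{\langle e,j+1\rangle}$ and $p\in\Pi_n$;
\item[(R5)] $x=\kappa_i\,x(u(\{i\},0))\,\kappa_i^{-1}$.
\end{enumerate}
Each relation (R1)--(R5) is described and checked in time polynomial in $j$. For (R1), one decides whether $p_1+\dots+p_l=0$ by computing, one tensor factor at a time, a basis for the span in $\F^l$ of the vectors of corresponding coordinates of $p_1,\dots,p_l$. Now let $e$ be the index of this machine, and put $R^j=R_{\langle e,j\rangle}$ and $P_j=\langle u\mid R^j\rangle$. By (R0), $x\mapsto x(u)$ defines a homomorphism $\Gamma\to P_j$.

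\emph{Completeness.} Call $j$ good if this homomorphism is injective. Suppose that $j+1$ is good. In $L(P_{j+1})^{\otimes2m}\rtimes\operatorname{Sym}(2m)$, put $u_s(v)=\bigotimes_{i\in v}u_s$, let $\sigma(c)$ and $\kappa_i$ be the evident permutations, and put $x=x(u(\{1\},0))$. This solves (R0)--(R5), so $j$ is good by Proposition \ref{succinct}(2).

If the search ever succeeded, then only (R0) would be output at all large levels. These levels would be good, hence all levels would be good, contradicting the success of the search. So the search never succeeds, which means that every level is good. The regular representation of $P_j$ therefore solves $R^j$ and has $\law x(u)=\lambda_\Gamma$.

\emph{Soundness.} We claim that there is $c_0>0$ such that, for all large $j$, every $u$ of defect at most $2^{-j}$ for $R^j$ gives rise to some $u'$ of defect at most $2^{-j-1}$ for $R^{j+1}$ with
\begin{equation}\label{step}
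W(\law x(u),\law x(u'))\le2^{-c_0j}.
\end{equation}
Write $\approx$ for equality up to an error that is exponentially small in $j$, uniformly in all the parameters. By Proposition \ref{succinct}(3), the unitaries $z_\nu(u)$ satisfy (R1)--(R5) up to such errors. By Lemma \ref{pure}(1), we may replace $u_s(\cdot)$ by a representation $\rho_s$ of $V\oplus V$, and $\sigma$ by a representation of $V$. We first show that
\begin{equation}\label{cov}
\sigma(c)\rho_s(v)\sigma(c)^*\approx\rho_s(c\cdot v)\qquad\text{for all }c\in V,\ v\in V\oplus V.
\end{equation}
For pure $c$ and $v$ this is (R2). Both sides are representations in $v$. Letting one act on the left of $L^2$ and the other on the right, Lemma \ref{pure}(2) gives \eqref{cov} for pure $c$ and all $v$. Now let $V$ act on $L^2$-valued functions on the probability space $V\oplus V$ by $(c\xi)(v)=\sigma(c)\xi(c\cdot v)\sigma(c)^*$. Lemma \ref{pure}(2), applied to the vector $\rho_s$, gives \eqref{cov} for every $c$ on average over $v$. As each $v$ is a sum of two uniformly distributed elements, \eqref{cov} follows.

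By (R3) and two applications of Lemma \ref{pure}(2), $\rho_s(S,0)$ nearly commutes with $\rho_{s'}(0,S')$ for all $S,S'$. If $S\cap S'=\emptyset$, conjugating by $\sigma(S')$ shows that $\rho_s(S,0)$ nearly commutes with $\rho_{s'}(S',0)$.

Let $[g,u_s]\in R^{j+1}$. By (R4) and Lemma \ref{pure}(2), $g(\rho([m],0))$ nearly commutes with every $\rho_s(S,0)$. Since $g$ has polynomial length,
$$g(\rho([m],0))\approx g(\rho(S,0))\,g(\rho([m]\setminus S,0)),$$
and the second factor nearly commutes with $\rho_s(S,0)$. Hence so does the first. Also $\rho_s(S,0)^2=1$.

Thus Proposition \ref{amp} applies to the tuples $\rho(S,0)$ and the words $R^{j+1}$, with $\e$ exponentially small, $\ell$ polynomial in $j$, and $m\ge2^{j^2}$. It gives $u'$ with the required defect, and (R5) gives \eqref{step}.

Starting at a large level $j_0$ and iterating the claim, we obtain a $W$-Cauchy sequence of laws. Each fixed relation of $\Gamma$ has area polynomial in $j$ over $R^j$, so the limit lies in $\cL(\Gamma)$. It is within $\sum_{j\ge j_0}2^{-c_0j}$ of the initial law. Hence, for large $j_0$, the conditions that $u$ has defect less than $2^{-j_0}$ for $R^{j_0}$ and that $\|x-x(u)\|_2<\e/2$ form an $\e$-test.
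\end{proof}

\section{Testing convex sets of laws}

We first pass from regular traces to arbitrary traces. Write $L=\SL_3(\Z)$.

\begin{prop}\label{groups}
Let $\Lambda$ be a group with a c.e.\ presentation on countably many generators, and let $x$ be a finite list of its generators. The set of laws of $x$ in representations of $\Lambda$ is testable.
\end{prop}

\begin{proof}
By Proposition \ref{succinct}, it suffices to treat $\cL(\Lambda)$ for a finite presentation $\Lambda=\langle x_1,\dots,x_r\mid R\rangle$.

Let $H\le\SL_2(\Z)\le L$ be the Sanov subgroup, which is free of rank two and has decidable membership. Let its generators act on $\Z$ by the shift and by the transposition $(0\ 1)$. Form the induced $L$-set $X=L\times_H\Z\supseteq\Z\supseteq\N$. For $w\in F_r$ and $S\subseteq X$, let $w^S\in F_r^X$ equal $w$ on $S$ and $1$ elsewhere. Put
$$\Gamma=\langle x_1^\N,\dots,x_r^\N,L\rangle\le F_r^X\rtimes L.$$
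The sets $g\N$ and $g'\N$ are disjoint unless $g^{-1}g'\in H$, in which case they differ by a computable finite set. So $\Gamma$ has solvable word problem. For finite $S\subseteq\N$ there is $h\in H$ with $h\N=\N\setminus S$, and then
\begin{equation}\label{bounded}
w^S=w^\N h(w^\N)^{-1}h^{-1}.
\end{equation}
Let $\Gamma_0$ be the set of products of at most $K$ elements of $L\cup\{(x_s^\N)^{\pm1}\}$, where $K$ is a large constant depending on $R$. By property (T) of $L$, in any unitary representation of $\Gamma$ on a Hilbert space, a vector moved at most $\delta$ by the generators is moved $O(\delta)$ by all of $\Gamma_0$.

The test uses tuples $a,a',b,b'$ indexed by the generators of $\Gamma$. We require that $(b,a')$ and $(b',a)$, with further variables, each pass a $\delta$-test for $\Gamma\times\Gamma$ from Theorem \ref{regular}. We also require the following up to an error less than $\delta$, using fixed words for the elements of $\Gamma$ involved:
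\begin{itemize}
\item $a$ commutes with $a'$, and $b(g)a'(g)=b'(g)a(g)$ for each generator $g$;
\item $b(w^\N)=a(w^\N)$ for $w\in R$;
\item $x_s=b(x_s^{\{0\}})\,a(x_s^{\{0\}})^*$ for $s\le r$.
\end{itemize}

For completeness, let $\varphi\in\cL(\Lambda)$. Extend the invariant trace $\varphi^{\otimes X}$ by zero from the normal subgroup $\bigoplus_X\Lambda$ to $\Lambda^X\rtimes L$. This gives a representation $\pi$ of $\Gamma$. Let $a,a'$ be regular representations in two further tensor factors, and put $b=\pi\otimes a$ and $b'=\pi\otimes a'$. Both pairs have the regular law, and the remaining conditions hold exactly with $\law x=\varphi$.

For soundness, write $\approx$ for errors $O(\delta)$. We may assume that $(b,a')$ and $(b',a)$ are representations of $\Gamma\times\Gamma$, so that $ba'$ and $b'a$ are representations of $\Gamma$. The remark on $\Gamma_0$, applied once and twice respectively, gives
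$$b(g)a'(g)\approx b'(g)a(g),\qquad a(g)a'(h)\approx a'(h)a(g)\qquad(g,h\in\Gamma_0).$$
So $z(g):=b(g)a(g)^*\approx b'(g)a'(g)^*$ nearly commutes with $a(\Gamma_0)$, and
$$z(gh)=b(g)z(h)a(g)^*\approx z(g)z(h)\qquad(g,h\in\Gamma_0).$$
By \eqref{bounded}, the unitaries $u_s(S)=z(x_s^S)$ satisfy the hypotheses of Proposition \ref{amp} with $\e=O(\delta)$, for every $m$. Each $u(\{i\})$ is within $O(\delta)$ of a unitary conjugate of $x$. Let $m\to\infty$. Any limit point of the resulting laws lies in $\cL(\Lambda)$ and is within $O(\delta)$ of $\law x$.
\end{proof}

\begin{lemma}\label{equations}
Let $\cC\subseteq\cL_k$ be effectively closed and convex. There is a c.e.\ system of $*$-polynomial equations over $\mathbb Q(i)$, in unitaries $x$ and countably many further unitaries, that is solvable in an extension exactly when $\law x\in\cC$.
\end{lemma}

\begin{proof}
Consider the pairs $(P,n)$, where $P\in\mathbb Q(i)[F_k]$ is self-adjoint of $\ell^1$-norm less than $1$ and $\lambda(P)>4/\sqrt n$ for all $\lambda\in\cC$. By compactness they form a c.e.\ set. For each pair impose, in new variables, the equation
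$$\frac1n\sum_{l=1}^nv_lP(x)v_l^*=\frac{2+w+w^*}4.$$
It forces $\tau(P(x))\ge0$, so by Hahn--Banach the system forces $\law x\in\cC$. Conversely, if $\law x\in\cC$, take the $v_l$ to be free Haar unitaries, free from $x$. By Voiculescu's norm inequality for free sums \cite{Voi}, the left side is within $4/\sqrt n$ of $\tau(P(x))$ in norm. It is therefore a positive contraction, and $w$ exists.
\end{proof}

The last step of the next proof adapts the product test for the Hadamard code \cite{ALMSS}.

\begin{thm}\label{convex}
Every effectively closed convex set of laws is testable.
\end{thm}

\begin{proof}
For commuting symmetries $y,y'$, let $y\wedge y'=(1+y+y'-yy')/2$. This symmetry equals $-1$ exactly where both $y$ and $y'$ do. Every Boolean function of commuting symmetries can be built from products, $\wedge$ and $-1$.

\emph{Step 1: reduction to group relations and $\wedge$.} Start with the system of Lemma \ref{equations}. Add a variable $\iota$ with the equation $\iota=i$, and write every variable, including $\iota$, as a product of four new involutions. After clearing denominators, doubling, and adding terms $1+(-1)$, each polynomial equation takes the form $\sum_{l\in\{0,1\}^d}w_l=0$, where the $w_l$ are words in the involutions.

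For each such equation add involutions $X_1,Z_1,\dots,X_d,Z_d$. They commute with the letters of the $w_l$ and with one another, except that $X_aZ_a=\iota^2Z_aX_a$. Let $p_l$ be the joint spectral projections of the $Z_a$, and let $f=\prod_a(1+X_a)/2$. For a letter $y$ we have $(1-2p_l)\wedge y=p_ly+1-p_l$, so $D=\sum_lp_lw_l$ is a word in such symmetries. Now $fDf=2^{-d}(\sum_lw_l)f$. Hence the equation holds exactly when $1-2f$ and $D(1-2f)D^*$ commute and their $\wedge$ is $1$.

We have obtained an equivalent c.e.\ system consisting of group relations, the equation $\iota=i$, and equations $y''=y\wedge y'$ among commuting involutions. Rewrite each of the last kind using
\begin{equation}\label{pad}
y\wedge y'=(y\alpha\wedge y'\beta)(\alpha\wedge y'\beta)(y\alpha\wedge\beta)(\alpha\wedge\beta),
\end{equation}
where $\alpha,\beta$ are new involutions commuting with $y,y'$ and with each other. Take them to have trace zero and to lie in new tensor factors. We see that every law in $\cC$ has a solution in which the two arguments of each $\wedge$ are independent and of trace zero.

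\emph{Step 2: reduction to a single $\wedge$.} Let $\cB$ be the ring of continuous functions $\{0,1\}^\N\to\F_2$, with coordinate functions $\xi_n$. Let $\cB_0$ and $\cB_1$ be the subrings of functions of the even and of the odd coordinates. Let $\Lambda$ be generated by the variables of the system, the additive group of $\cB$, and the conjugating letters below. Its relations are the group relations of the system and the following:
\begin{itemize}
\item $\iota$ is central and $\iota^4=1$, and the variables of the system commute with $\cB_1$;
\item for each equation $y''=y\wedge y'$, a letter commuting with $\cB_1$ conjugates $(y,y',y'')$ to the triple $\Xi=(\xi_0,\xi_2,\xi_0\cdot\xi_2)$, where $\cdot$ is the ring product;
\item for each pair $f,g\in\cB$ of independent uniform bits, a letter conjugates $(f,g,f\cdot g)$ to $\Xi$;
\item two letters implement the natural ring isomorphisms $\cB\to\cB_0$ and $\cB\to\cB_1$.
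\end{itemize}
Take a $\delta$-test from Proposition \ref{groups} for $(x,\iota,\Xi)$. Add the open conditions $\|\iota-i\|_2<\delta$ and $\|\Xi_3-\Xi_1\wedge\Xi_2\|_2<\delta$.

For completeness, take a solution as at the end of Step 1, and represent $f\in\cB$ by $(-1)^f$. Tensor with $L^\infty$ of the even coordinates, and adjoin the first family of conjugating letters by Fact \ref{ext}. Then tensor with $L^\infty$ of the odd coordinates and adjoin the others.

For soundness, we may assume that we have a representation of $\Lambda$ satisfying the two added conditions up to $O(\delta)$. Its spectral measure on $\cB$ is a random additive map $\chi:\cB\to\F_2$. Consider the bilinear form $\omega(f,g)=\chi(f\cdot g)-\chi(f)\chi(g)$. For independent uniform $f,g$ we have $\Pr[\omega(f,g)\ne0]=O(\delta^2)$. Padding with two unused coordinates, as in \eqref{pad}, gives the same bound for all $f,g$. A nonzero bilinear form on a finite $\F_2$-space is nonzero on at least a quarter of all pairs. Exhausting $\cB$ by finite subspaces, we get $\Pr[\omega\ne0]=O(\delta^2)$.

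Let $e$ and $e_1$ be the spectral projections on which $\chi$ is multiplicative on $\cB$ and on $\cB_1$. Then $e\le e_1$, and the two are conjugate, so $e=e_1$. Thus $e$ commutes with the variables of the system and with the first family of conjugating letters. Every $\wedge$-equation therefore holds on $e$. Cutting further by the central projection on which $\iota=i$, we obtain an exact solution on a corner of trace $1-O(\delta^2)$. So $\law x$ is within $O(\delta)$ of $\cC$.
\end{proof}

So far, exact solutions live in extensions. We bring them into the original factor by the basic construction argument of Christensen and Popa (see \cite{Po}).

\begin{thm}\label{realize}
Let $\cC\subseteq\cL_k$ be effectively closed and convex, and let $\e>0$. There is an open set $\mathcal O\subseteq\cL_{k+l}$, whose projection contains $\cC$, with the following property. If $(x,y)$ lies in a II$_1$ factor $M$ and has law in $\mathcal O$, then some amplification $M^s$ contains a tuple whose law lies in $\cC$ and is within $\e$ of $\law x$.
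\end{thm}

\begin{proof}
By Lemmas \ref{equations} and \ref{words}(2), $\cC$ is the set of laws of $x(v)$, for fixed words $x(\cdot)$, where $v$ ranges over the $4$-tuples solving a c.e.\ system of $*$-polynomial equations. Fix an embedding $F_4\le L$. Let $\cC'$ be the set of laws of $(v,a,b)$ such that $v$ is a solution, $a$ and $b$ are representations of $L$, $v$ commutes with $a$, and $b(g)=v(g)a(g)$ for $g\in F_4$. This set is effectively closed and convex. By Fact \ref{ext}, every solution $v$ extends to such a triple, with $a$ regular and $b$ conjugate to $a$. Let $\mathcal O$ consist of a $\delta$-test for $\cC'$ together with the condition $\|x-x(v)\|_2<\delta$.

Suppose that $M$ contains a tuple with law in $\mathcal O$. Then an extension $N$ contains $(v,a,b)$ with law in $\cC'$, within $\delta$ of the corresponding part $(v^0,a^0,b^0)$ of that tuple. In the basic construction $\langle N,e_M\rangle$, where $\Tr(e_M)=1$, the projection $e_M$ commutes up to $O(\delta)$ with $a$ and $b$ on the generators of $L$. By property (T) it does so on all of $L$. Since $v(g)=b(g)a(g)^*$,
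$$\sup_{g\in F_4}\|v(g)e_Mv(g)^*-e_M\|_2=O(\delta).$$
The element of least $2$-norm in the closed convex hull of this orbit is a positive contraction commuting with $v$. Its spectral projection $q$ for $(1/2,1]$ satisfies $\|q-e_M\|_2=O(\delta)$.

The tuple $vq$ solves the same equations as $v$, in the algebra $q\langle N,e_M\rangle q\cong M^{\Tr(q)}$. So $\law x(vq)\in\cC$. Since $\|vq-v^0e_M\|_2=O(\delta)$, Lemma \ref{corner} shows that this law is within $O(\delta)$ of $\law x$.
\end{proof}

\begin{cor}\label{universal}
A locally universal II$_1$ factor $M$ contains every computable tracial von Neumann algebra $N$.
\end{cor}

\begin{proof}
Fix a generating family of unitaries of $N\otimes\R$ with computable law, indexed by $\{0,1\}^*$. Let $\cC$ be the set of laws of $4$-tuples $v$ for which $(z_\nu(v))_\nu$ has this law. It is nonempty, effectively closed and convex. Since $M$ meets every nonempty open set of laws, Theorem \ref{realize} embeds $N\otimes\R$ in some $M^s$. Hence $N\otimes\R^{1/s}$ embeds in $M$.
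\end{proof}

\section{The main theorem}

\begin{fact}[\cite{GHS}]
E.c.\ factors are McDuff and locally universal. In particular, they are isomorphic to all of their amplifications.
\end{fact}

If $M$ is e.c., then any open condition on laws, with parameters from $M$, that is satisfied in an extension is satisfied in $M$. The \textbf{age} $\cA(M)$ is the set of laws of tuples in $M$.

\begin{lemma}\label{homog}
Let $M$ be e.c.
\begin{enumerate}
\item If $x,x'$ are tuples in $M$ with $W(\law x,\law x')<\e$, then $\|x-ux'u^*\|_2<\e$ for some $u\in U(M)$.
\item $\cA(M)$ is $W$-closed.
\item If $N$ is generated by a sequence of unitaries whose initial segments have laws in $\cA(M)$, then $N$ embeds in $M$.
\item If $N$ is e.c.\ and $\cA(N)=\cA(M)$, then $N\cong M$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), such a unitary exists in an extension by Fact \ref{ext}, and hence in $M$. For (2) and (3), use (1) to conjugate successive realizations into a Cauchy sequence. In (4), there are embeddings in both directions by (3). Both compositions are approximately inner by (1), so Elliott's approximate intertwining argument, in $2$-norm, gives an isomorphism.
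\end{proof}

\begin{prop}\label{transfer}
Let $M$ be e.c., let $\cC\subseteq\cL_{k+l}$ be effectively closed and convex, and let $x$ be a $k$-tuple in $M$ whose law is in the projection of $\cC$. For every $\e>0$, there is $(x',y')$ in $M$ with law in $\cC$ and $\|x-x'\|_2<\e$.
\end{prop}

\begin{proof}
Take $\mathcal O$ from Theorem \ref{realize}. The tuple $x$ can be completed to one with law in $\mathcal O$ in an extension, and hence in $M$. So $M^s\cong M$ contains a tuple with law in $\cC$ whose first part has law close to $\law x$. Apply Lemma \ref{homog}(1).
\end{proof}

The group $G$ has property (T), because it is boundedly generated by two copies of $\Z^3\rtimes\SL_3(\Z)$. Every $\nu\in\Prob(\T)$ equals $\nu_\pi$ for some representation $\pi$: extend the corresponding trace on $\langle\zeta\rangle$ by zero. We write $\|\cdot\|$ for the total variation norm.

\begin{lemma}\label{rigid}
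If $\pi,\pi'$ are representations of a property (T) group $\Gamma$ in one algebra, then $\|\pi(a)-\pi'(a)\|_2=O(\|\pi-\pi'\|_2)$ uniformly over contractions $a\in C^*(\Gamma)$. In particular, for $\Gamma=G$ we have $\|\nu_\pi-\nu_{\pi'}\|=O(W(\law\pi,\law\pi'))$.
\end{lemma}

\begin{proof}
Property (T) gives $\xi\in L^2$ with $\|\xi-1\|_2=O(\|\pi-\pi'\|_2)$ and $\pi(a)\xi=\xi\pi'(a)$ for all $a$.
\end{proof}

The next argument is the separability argument for property (T), as used in \cite{Oz,NPS}.

\begin{lemma}\label{band}
If $M$ is e.c., there is $\mu_M\in\Prob(\T)$ with
$$\{\nu_\pi\mid\pi:G\to U(M)\}=\{\nu\in\Prob(\T):\nu\ll\mu_M\}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{rigid}, the left side has a norm-dense sequence $(\nu_n)_{n\ge1}$. Put $\mu_M=\sum2^{-n}\nu_n$, which gives one inclusion. All nonzero corners of $M$ are isomorphic to $M$. Hence the left side is closed under countable convex combinations, and under conditioning on Borel sets of positive measure. Every $\nu\ll\mu_M$ is a countable convex combination of conditionings of $\mu_M$.
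\end{proof}

\begin{defn}\label{scottdef}
We call $\mu\in\Prob(\T)$ a \textbf{Scott measure} if the following holds. Let $\cC\subseteq\Prob(\T)^3$ be effectively closed and convex, let $(\nu_1,\nu_2,\nu_3)\in\cC$ with $\nu_1,\nu_2\ll\mu$, and let $\e>0$. Then there is $(\nu_1',\nu_2',\nu_3')\in\cC$ with $\nu_3'\ll\mu$ and $\|\nu_i-\nu_i'\|<\e$ for $i=1,2$.
\end{defn}

We now recover laws from measures. For each $k$, fix a computable space-filling curve $\beta_k$ from $\T$ onto the Hilbert cube containing $\cL_k$. Call $\nu\in\Prob(\T)$ a \textbf{$k$-code} if it is supported on $\beta_k^{-1}(\cL_k)$, and then put
$$[\nu]=\int\beta_k\,d\nu\in\cL_k.$$
The $k$-codes form an effectively closed convex set. The map $\nu\mapsto[\nu]$ is computable, affine and onto $\cL_k$, and $W([\nu],[\nu'])=O(\|\nu-\nu'\|^{1/2})$. Let $\cA(\mu)$ be the union over $k$ of the $W$-closures of the sets $\{[\nu]:\nu\ll\mu\text{ is a $k$-code}\}$.

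\begin{prop}\label{age}
If $M$ is e.c., then $\cA(M)=\cA(\mu_M)$ and $\mu_M$ is a Scott measure.
\end{prop}

\begin{proof}
Consider the laws of pairs $(x,\pi)$ in which $\pi$ represents $G$, $\nu_\pi$ is a $k$-code, and $\law x=[\nu_\pi]$. They form an effectively closed convex set. Every $k$-tuple $x$ can be completed to such a pair in an extension, and so can every $\pi$ for which $\nu_\pi$ is a $k$-code.

Proposition \ref{transfer}, applied to $x$ in $M$, gives $\cA(M)\subseteq\cA(\mu_M)$. Applied to $\pi$ in $M$, it gives $\pi'$ arbitrarily near $\pi$ with $[\nu_{\pi'}]\in\cA(M)$. Lemmas \ref{rigid} and \ref{homog}(2) then give $[\nu_\pi]\in\cA(M)$, and the reverse inclusion follows.

Given the data of Definition \ref{scottdef}, choose $\pi_1,\pi_2$ in $M$ with $\nu_{\pi_i}=\nu_i$. Apply Proposition \ref{transfer} to $(\pi_1,\pi_2)$ and the set of laws of triples of representations whose measures lie in $\cC$. Then use Lemma \ref{rigid}.
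\end{proof}

\begin{prop}\label{exist}
Every Scott measure $\mu$ is equivalent to $\mu_M$ for some e.c.\ factor $M$.
\end{prop}

\begin{proof}
Put $\cA=\cA(\mu)$. It is $W$-separable, and it meets each $\cL_k$ by the Scott property. We claim:

\smallskip
\noindent$(*)$ If an effectively closed convex set $\cC$ of triples of laws contains $(\lambda_1,\lambda_2,\lambda_3)$ with $\lambda_1,\lambda_2\in\cA$, then it contains $(\lambda_1',\lambda_2',\lambda_3')$ with $\lambda_3'\in\cA$ and with $\lambda_1',\lambda_2'$ arbitrarily close to $\lambda_1,\lambda_2$.
\smallskip

Indeed, for rational $\e>0$ choose codes $\nu_i\ll\mu$ with $W([\nu_i],\lambda_i)\le\e$ for $i=1,2$. Apply the Scott property to the set of triples of codes $(\eta_1,\eta_2,\eta_3)$ for which some $(\lambda_1',\lambda_2',[\eta_3])\in\cC$ satisfies $W([\eta_i],\lambda_i')\le\e$ for $i=1,2$.

Every tuple in $W^*(x)$ is a limit of tuples $(\exp(iP_j(x)))_j$, where the $P_j$ are self-adjoint polynomials over $\mathbb Q(i)$. These expressions define computable, affine, $W$-continuous maps on laws. Applying $(*)$ to their graphs shows that
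\begin{equation}\label{hered}
\law x\in\cA\quad\Longrightarrow\quad\cA(W^*(x))\subseteq\cA.
\end{equation}

Using $(*)$, choose $\lambda_n\in\cA\cap\cL_{k_n}$, with $k_n$ nondecreasing, so that the restriction of $\lambda_{n+1}$ to the first $k_n$ variables is within $2^{-n}$ of $\lambda_n$. At each stage we also attend to one of the following countably many tasks, each of which is scheduled infinitely often.
\begin{enumerate}
\item[(a)] For $\lambda$ in a fixed countable dense subset of $\cA$: make some marginal of $\lambda_{n+1}$ lie within $2^{-n}$ of $\lambda$.
\item[(b)] For a closed rational box $B\subseteq\cL_{k+l}$: suppose that $k\le k_n$ and that $\lambda_n$ has an extension by $l$ variables $y$ in which $(x_1,\dots,x_k,y)$ has law in $B$. Then make the corresponding marginal of $\lambda_{n+1}$ lie in $B$.
\end{enumerate}
Realize the $\lambda_n$ in a single algebra by tuples $x^n$ with $\|x^{n+1}_i-x^n_i\|_2\le2^{-n}$ for $i\le k_n$. Let $M$ be generated by the limits $x_i$. By \eqref{hered} and (a), $\cA(M)$ is a dense subset of $\cA$.

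Let $y$ be a tuple in an extension of $M$, and let $B$ contain the law of $(x_1,\dots,x_k,y)$ in its interior. For large $n$, the law of $(x^n_1,\dots,x^n_k,y)$ lies in $B$. So task (b) for $B$ is carried out at arbitrarily late stages, and $M$ contains tuples $y'$ for which the law of $(x_1,\dots,x_k,y')$ is arbitrarily close to $B$. It follows that every extension of $M$ embeds in $M^\U$ over $M$. Applying this to a II$_1$ factor containing $M$ shows that $M$ is a II$_1$ factor. Thus $M$ is e.c., and $\cA(M)=\cA$ by Lemma \ref{homog}(2).

It remains to compare $\mu$ and $\mu_M$. First consider the pairs $(\nu,\eta)$ in which $\eta$ codes the law of a representation $\pi$ of $G$ with $\nu_\pi=\nu$. By the Scott property, $\mu$ is a norm limit of measures $\nu_\pi$ with $\law\pi\in\cA$. Hence $\mu\ll\mu_M$.

Conversely, let $\pi:G\to U(M)$, let $\e>0$ be rational, and choose a code $\eta_0\ll\mu$ with $W([\eta_0],\law\pi)\le\e$. Consider the pairs $(\eta,\nu_{\pi'})$ in which $\eta$ is a code, $\pi'$ represents $G$, and $W([\eta],\law\pi')\le\e$. The Scott property gives $\pi'$ with $\nu_{\pi'}\ll\mu$ and $W(\law\pi,\law\pi')\le3\e$. By Lemma \ref{rigid}, letting $\e\to0$ gives $\nu_\pi\ll\mu$.
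\end{proof}

We can now prove the main result.

\begin{thm}[Theorem A]
The map $M\mapsto\mu_M$ induces a bijection from the isomorphism classes of e.c.\ factors onto the equivalence classes of Scott measures. Moreover, $M$ embeds in $N$ if and only if $\mu_M\ll\mu_N$.
\end{thm}

\begin{proof}
An embedding $M\hookrightarrow N$ gives $\mu_M\ll\mu_N$ by Lemma \ref{band}. Conversely, $\mu_M\ll\mu_N$ gives $\cA(M)\subseteq\cA(N)$ by Proposition \ref{age}. Lemma \ref{homog} then gives an embedding, and an isomorphism if the measures are equivalent. Propositions \ref{age} and \ref{exist} identify the range.
\end{proof}

\begin{cor}
Every e.c.\ factor $M$ is isomorphic to $M^{\mathrm{op}}$.
\end{cor}

\begin{proof}
The factor $M^{\mathrm{op}}$ is e.c. Let $\alpha$ be conjugation of $G$ by $\operatorname{diag}(-1,1,1,1,1)$, so that $\alpha(\zeta)=\zeta^{-1}$. If $\pi$ represents $G$ in $M$, then $g\mapsto\pi(\alpha(g))^*$ represents $G$ in $M^{\mathrm{op}}$ with the same measure. By symmetry, $\mu_M$ and $\mu_{M^{\mathrm{op}}}$ are equivalent.
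\end{proof}

\section{The case of Scott sets}

A \textbf{Scott set} is a nonempty family $\cS\subseteq\mathcal P(\N)$, closed under join and Turing reducibility, such that every infinite binary tree in $\cS$ has a path in $\cS$. An object is \textbf{$\cS$-computable} if it is computable from a member of $\cS$. We use two standard facts; see \cite[Section VIII.2]{Sim}.

\begin{fact}\label{wkl}
If $\cS$ is a Scott set, then every nonempty subset of the Hilbert cube that is effectively closed relative to a member of $\cS$ has an $\cS$-computable point. Only the computable sets belong to all countable Scott sets.
\end{fact}

For a countable Scott set $\cS$, put $\mu_\cS=\sum_{n\ge1}2^{-n}\nu_n$, where $(\nu_n)$ lists the $\cS$-computable members of $\Prob(\T)$.

\begin{thm}\label{scott}
The measure $\mu_\cS$ is a Scott measure. The age of the corresponding factor $M_\cS$ is the $W$-closure of the $\cS$-computable laws. Moreover, $M_\cS$ embeds in $M_{\cS'}$ if and only if $\cS\subseteq\cS'$.
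\end{thm}

\begin{proof}
Approximating densities by trigonometric polynomials shows that the $\cS$-computable measures are norm-dense among the $\nu\ll\mu_\cS$. Given the data of Definition \ref{scottdef}, with $\e$ rational, choose $\cS$-computable $\eta_i$ within $\e/3$ of $\nu_i$ for $i=1,2$. The triples in $\cC$ with $\|\nu_i'-\eta_i\|\le\e/3$ form a nonempty set to which Fact \ref{wkl} applies. So $\mu_\cS$ is a Scott measure.

By Fact \ref{wkl}, the $\cS$-computable laws are exactly those with $\cS$-computable codes. Proposition \ref{age} now identifies the age. Finally, an atom of a measure is computable from that measure, being isolated among the finitely many points of at least a given rational mass. So the atoms of $\mu_\cS$ are exactly the $\cS$-computable points of $\T$. Hence $\mu_\cS\ll\mu_{\cS'}$ if and only if $\cS\subseteq\cS'$.
\end{proof}

Together with Corollary \ref{universal} and Fact \ref{wkl}, the next result completes the proof of Theorem B.

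\begin{cor}
Let $\Gamma$ be a countable property (T) group. Then $L(\Gamma)$ embeds in $M_\cS$ if and only if the word problem of $\Gamma$ belongs to $\cS$.
\end{cor}

\begin{proof}
If the word problem belongs to $\cS$, then $\lambda_\Gamma$ is $\cS$-computable. Conversely, suppose that $\lambda_\Gamma\in\cA(M_\cS)$. By Shalom \cite{Sha}, $\Gamma$ is a quotient of a finitely presented property (T) group $\widetilde\Gamma$, whose generators we use. For small rational $\e$, choose an $\cS$-computable law $\lambda$ within $\e$ of $\lambda_\Gamma$. By Fact \ref{wkl}, there is an $\cS$-computable $\psi\in\cL(\widetilde\Gamma)$ within $\e$ of $\lambda$. Lemma \ref{rigid} gives $\sup_g|\psi(g)-\lambda_\Gamma(g)|<1/3$, so $\psi$ decides the word problem.
\end{proof}

We return to the factors used in \cite{Go}. A class of factors is \textbf{extensive} if every II$_1$ factor embeds in one of its members, and \textbf{model-complete} if embeddings between its members are elementary. The \textbf{infinitely generic} factors form the largest class with both properties; see \cite{FGHS} and \cite[Section 2]{Go}.

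\begin{cor}
Let $(\N,\cS)$ be a countable elementary substructure of the standard model $(\N,\mathcal P(\N))$ of second-order arithmetic. Then $M_\cS$ is infinitely generic. Every II$_1$ factor embeds in a factor of this form.
\end{cor}

\begin{proof}
Such an $\cS$ is a Scott set, and any subset of $\N$ belongs to one. So these factors form an extensive class, by Theorem \ref{scott} and Lemma \ref{homog}(3). We show that the class is model-complete.

We may let quantifiers range over unitaries, since each contraction in a II$_1$ factor is the average of two unitaries. By Lemma \ref{homog}(1), the value of a formula at a tuple of $M_\cS$ is a $W$-continuous function of its law. Suppose that $\lambda$ is $\cS$-computable. Its $\cS$-computable extensions are dense among its extensions in $\cA(M_\cS)$: approximate a given extension by an $\cS$-computable law $\lambda'$, and apply Fact \ref{wkl} to the extensions of $\lambda$ near $\lambda'$. A quantifier at $\lambda$ may therefore be evaluated over the $\cS$-computable extensions of $\lambda$.

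By induction, for each formula $\varphi$, the relation $\varphi(\lambda)<s$, for $\cS$-computable $\lambda$ and rational $s$, is defined in $(\N,\cS)$ by a formula independent of $\cS$. Now suppose that $M_\cS\subseteq M_{\cS'}$ are in our class. Then $\cS\subseteq\cS'$, so formulas take the same values in the two factors at tuples with $\cS$-computable laws. These tuples are dense in $M_\cS$ by Theorem \ref{scott} and Lemma \ref{homog}(1). Hence the inclusion is elementary.
\end{proof}

\begin{question}
Does every infinitely generic factor arise in this way?
\end{question}

\begin{rmk}
Our arguments do not relativize to $\R^\U$-embeddable factors, and we make no claim about Popa's original problem. Fact \ref{ext} uses amalgamated free products over nonamenable algebras, which need not preserve embeddability \cite{ALT}. Indeed, the embeddable analogue of Theorem B is false, as $\R$ is e.c.\ among embeddable factors \cite{FGHS}.
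\end{rmk}

\begin{thebibliography}{99}

\bibitem{ALT} V. Alekseev, J. Liu, and A. Thom, \textit{Spectral gap, internality of relative commutants, and non-hyperlinear groups}, arXiv 2609.37761.

\bibitem{ALMSS} S. Arora, C. Lund, R. Motwani, M. Sudan, and M. Szegedy, \textit{Proof verification and the hardness of approximation problems}, J. ACM \textbf{45} (1998).

\bibitem{AM} J. Arulseelan and A. Manzoor, \textit{The universal theory of locally universal tracial von Neumann algebras is not computable}, arXiv 2508.21709.

\bibitem{BVY} M. Bavarian, T. Vidick, and H. Yuen, \textit{Anchored parallel repetition for nonlocal games}, SIAM J. Comput. \textbf{51} (2022).

\bibitem{BV} P. Biane and D. Voiculescu, \textit{A free probability analogue of the Wasserstein metric on the trace-state space}, Geom. Funct. Anal. \textbf{11} (2001).

\bibitem{BORS} J.-C. Birget, A. Yu. Olshanskii, E. Rips, and M. V. Sapir, \textit{Isoperimetric functions of groups and computational complexity of the word problem}, Ann. of Math. \textbf{156} (2002).

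\bibitem{CVY} M. Chapman, T. Vidick, and H. Yuen, \textit{Efficiently stable presentations from error-correcting codes}, Discrete Analysis 2026:1.

\bibitem{CDI} I. Chifan, D. Drimbe, and A. Ioana, \textit{Embedding universality for II$_1$ factors with property (T)}, arXiv 2205.07442.

\bibitem{CDI2} I. Chifan, D. Drimbe, and A. Ioana, \textit{Tensor product indecomposability results for existentially closed factors}, arXiv 2208.00259.

\bibitem{Co} A. Connes, \textit{Classification of injective factors}, Ann. of Math. \textbf{104} (1976).

\bibitem{DOT} M. De Chiffre, N. Ozawa, and A. Thom, \textit{Operator algebraic approach to inverse and stability theorems for amenable groups}, Mathematika \textbf{65} (2019).

\bibitem{FGHS} I. Farah, I. Goldbring, B. Hart, and D. Sherman, \textit{Existentially closed II$_1$ factors}, Fund. Math. \textbf{233} (2016).

\bibitem{Go} I. Goldbring, \textit{On Popa's factorial commutant embedding problem}, Proc. Amer. Math. Soc. \textbf{148} (2020).

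\bibitem{Go2} I. Goldbring, \textit{Model theory and ultrapower embedding problems in operator algebras}, arXiv 2210.01223.

\bibitem{GHS} I. Goldbring, B. Hart, and T. Sinclair, \textit{The theory of tracial von Neumann algebras does not have a model companion}, J. Symbolic Logic \textbf{78} (2013).

\bibitem{GH} W. T. Gowers and O. Hatami, \textit{Inverse and stability theorems for approximate representations of finite groups}, Sb. Math. \textbf{208} (2017).

\bibitem{Hig} G. Higman, \textit{Subgroups of finitely presented groups}, Proc. Roy. Soc. Ser. A \textbf{262} (1961).

\bibitem{IT} A. Ioana and H. Tan, \textit{Existential closedeness and the structure of bimodules of II$_1$ factors}, arXiv 2306.00474.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \textit{MIP$^*=$RE}, arXiv 2001.04383.

\bibitem{tensor} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \textit{Quantum soundness of testing tensor codes}, Discrete Analysis 2022:17.

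\bibitem{Lin} J. Lin, \textit{MIP$^{\mathrm{co}}=$coRE}, arXiv 2510.07162.

\bibitem{Mac} A. Macintyre, \textit{Omitting quantifier-free types in generic structures}, J. Symbolic Logic \textbf{37} (1972).

\bibitem{Mon} N. Monod, \textit{Lamplighters and the bounded cohomology of Thompson's group}, Geom. Funct. Anal. \textbf{32} (2022).

\bibitem{MNY} H. Mousavi, S. S. Nezhadi, and H. Yuen, \textit{Nonlocal games, compression theorems, and the arithmetical hierarchy}, STOC 2022.

\bibitem{Neu} B. H. Neumann, \textit{The isomorphism problem for algebraically closed groups}, in Word Problems, North-Holland, 1973.

\bibitem{NPS} R. Nicoara, S. Popa, and R. Sasyk, \textit{On II$_1$ factors arising from $2$-cocycles of $w$-rigid groups}, J. Funct. Anal. \textbf{242} (2007).

\bibitem{Oz} N. Ozawa, \textit{There is no separable universal II$_1$-factor}, Proc. Amer. Math. Soc. \textbf{132} (2004).

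\bibitem{Po} S. Popa, \textit{Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. \textbf{165} (2006).

\bibitem{dlS} M. de la Salle, \textit{Spectral gap and stability for groups and non-local games}, arXiv 2204.07084.

\bibitem{Sha} Y. Shalom, \textit{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000).

\bibitem{Sim} S. G. Simpson, \textit{Subsystems of Second Order Arithmetic}, second edition, Cambridge Univ. Press, 2009.

\bibitem{Voi} D. Voiculescu, \textit{Addition of certain non-commuting random variables}, J. Funct. Anal. \textbf{66} (1986).

\bibitem{Zie} M. Ziegler, \textit{Algebraisch abgeschlossene Gruppen}, in Word Problems II, North-Holland, 1980.

\end{thebibliography}
\end{document}
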